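\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Non-uniqueness for the anisotropic Calder\'on problem on every manifold and for every non-Osgood modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be any compact connected manifold with boundary of dimension at least three, and let $\Gamma$ be any open subset of $\partial M$ which is not dense. For every modulus of continuity $\omega$ with $\int_0^1ds/\omega(s)<\infty$, every smooth metric on $M$ is a $C^\omega$ limit of metrics which are smooth in the interior and which share their Dirichlet-to-Neumann map on $\Gamma$ with a continuum of pairwise non-isometric metrics. Daud\'e, Kamran and Nicoleau had obtained H\"older examples on a toroidal ring, with data on one end. We also give counterexamples at non-zero frequencies, and at every negative frequency we obtain them with data on the whole boundary. The proofs rest on a counterexample to unique continuation which is assembled from wave packets with random coefficients and needs no separation of variables.

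\vspace{0.3cm}
\noindent\textit{Keywords}. Inverse problems, Anisotropic Calder\'on problem, Unique continuation, Osgood condition.

\noindent\textit{2020 Mathematics Subject Classification}. Primary 35R30; Secondary 35B60, 58J32.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Calder\'on problem and a conformal gauge}

The anisotropic Calder\'on problem asks whether boundary measurements determine a Riemannian metric up to isometry. In dimension $n\geq3$, a positive answer has recently been given for smooth metrics, even with data on an arbitrary open part of the boundary \cite{OA1,CFKU}. For H\"older metrics, Daud\'e, Kamran and Nicoleau \cite{DKN} found a counterexample on $[0,1]\times T^{n-1}$, with data on one of the two ends. We show here that this failure occurs on every manifold, next to every smooth metric, and however small the inaccessible open part of the boundary may be.

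Throughout, $M$ is a smooth compact connected manifold of dimension $n\geq3$ with non-empty boundary, and $\Gamma\subset\partial M$ is open and non-empty. For a continuous metric $g$ and a frequency $\lambda\in\R$, put
$$
Q_g(f,f')=\int_M\big(\langle df,df'\rangle_g-\lambda ff'\big)\,dVol_g .
$$
Suppose that $\lambda$ is not a Dirichlet eigenvalue of $-\Delta_g$. The partial Dirichlet-to-Neumann (DN) map is the bilinear form
$$
\langle\Lambda_{g,\Gamma}(\lambda)\psi\,|\,\psi'\rangle=Q_g(f,f').
$$
Here $\psi,\psi'\in H^{1/2}(\partial M)$ are supported in $\Gamma$, the functions $f,f'\in H^1(M)$ have traces $\psi,\psi'$, and $Q_g(f,\cdot)=0$ on $H^1_0(M)$. We write $\Lambda_{g,\Gamma}=\Lambda_{g,\Gamma}(0)$. These maps do not change when $g$ is pulled back by a diffeomorphism fixing $\Gamma$ pointwise. Our counterexamples will have different volumes, so that they are related by no isometry at all.

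It is convenient to use conductivities. Fix a smooth positive density $dm$ and let $\dv$ be the associated divergence. The conductivity of $g$ is the contravariant tensor $A$ defined by $A\,dm=g^{-1}dVol_g$. In coordinates where $dm=dx$, set $J(A)=(\det A)^{1/(n-2)}$. Then
$$
g=J(A)A^{-1},\qquad dVol_g=J(A)\,dm,\qquad \Delta_gu=J(A)^{-1}\dv(A\,du).
$$
Thus every positive symmetric $A$ is the conductivity of a unique metric. We put
$$
\beta=\frac4{n-2},\qquad p=1+\beta .
$$
The following invariance is, for $\lambda=0$, the one used in \cite[Proposition 1.2]{DKN}.

\begin{prop}\label{gauge}
Let $g$ be a continuous metric with conductivity $A$, and assume that $\lambda$ is not a Dirichlet eigenvalue of $-\Delta_g$. Let $w\in C^\infty(M)$ be positive. Assume that the vector field $A\,dw$ is smooth on $M$ and that
\begin{equation}\label{eqw}
\dv(A\,dw)=\lambda J(A)(w^p-w)\ \text{ on }M,\qquad w=1,\quad A\,dw=0\ \text{ on }\Gamma .
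\end{equation}
Then $\Lambda_{w^\beta g,\Gamma}(\lambda)$ is defined and equals $\Lambda_{g,\Gamma}(\lambda)$.
\end{prop}

\begin{proof}
The metric $w^\beta g$ has conductivity $w^2A$ and volume element $w^{p+1}dVol_g$. Let $f,f'\in H^1(M)$ have traces supported in $\Gamma$. We have
$$
w^2\langle df,df'\rangle_g=\langle d(wf),d(wf')\rangle_g-\langle dw,d(wff')\rangle_g .
$$
Since $wff'\in W^{1,1}(M)$ has zero trace outside $\Gamma$, Green's formula and \eqref{eqw} give
$$
\int_M\langle dw,d(wff')\rangle_g\,dVol_g=\lambda\int_M(w^2-w^{p+1})ff'\,dVol_g .
$$
Hence $Q_{w^\beta g}(f,f')=Q_g(wf,wf')$. Multiplication by $w$ is an automorphism of $H^1_0(M)$ and preserves traces supported in $\Gamma$, and the result follows.
\end{proof}

\subsection{Statement of the main results}

A \emph{modulus of continuity} is a continuous, concave, non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ which vanishes exactly at $0$. The $C^\omega$ norm of a tensor is the sum of its sup norm and of $\sup|f(x)-f(y)|/\omega(|x-y|)$, taken over its components $f$ in a fixed finite atlas. We call $\omega$ \emph{non-Osgood} if
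\begin{equation}\label{osgood}
\int_0^1\frac{ds}{\omega(s)}<\infty .
\end{equation}
An example is $\omega(s)=s\log^a(1/s)$ for small $s$, with $a>1$. For this choice, $C^\omega$ is contained in all the H\"older classes $C^{0,\alpha}$, $\alpha<1$.

\begin{thm}\label{Main}
Assume that $\overline\Gamma\neq\partial M$. Let $\omega$ be a non-Osgood modulus, $g_0$ a smooth metric on $M$, and $\epsilon>0$. There exist a metric $g$, smooth in the interior of $M$ and satisfying $\|g-g_0\|_{C^\omega}<\epsilon$, and a function $u\in C^\infty(M)$, with the following property. For all $s$ in a neighbourhood of $0$, the conformal factors $c_s=(1+su)^{1/(n-2)}$ satisfy
$$
\Lambda_{c_s^4g,\Gamma}=\Lambda_{g,\Gamma},
$$
while the metrics $c_s^4g$ have pairwise distinct volumes.

In place of smoothness in the interior, one may require that $g=g_0$ and $u=0$ outside a prescribed neighbourhood of a point of $\partial M\setminus\overline\Gamma$.
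\end{thm}

The case $M=[0,1]\times T^{n-1}$, $\Gamma=\{1\}\times T^{n-1}$ is the setting of \cite[Theorem 1.1]{DKN}. Theorem \ref{Main} also applies to a Euclidean ball, with conductivities close to the identity and with data on the complement of an arbitrarily small closed cap. In particular the boundary may be smooth and connected. The last remark of \cite{DKN} proposed to obtain a connected boundary by allowing corners.

Our second result concerns non-zero frequencies. When $\lambda<0$, no part of the boundary has to be withheld.

\begin{thm}\label{Freq}
Let $\omega$ be a non-Osgood modulus and let $\lambda\neq0$.
\begin{enumerate}
\item[(i)] Assume that $\overline\Gamma\neq\partial M$, and let $g_0$ be a smooth metric for which $\lambda$ is not a Dirichlet eigenvalue. Every $C^\omega$ neighbourhood of $g_0$ contains two conformal metrics $g_\pm$, smooth in the interior and of different volumes, with $\Lambda_{g_+,\Gamma}(\lambda)=\Lambda_{g_-,\Gamma}(\lambda)$.
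\item[(ii)] Assume that $\lambda<0$. On every $M$ there are two conformal $C^\omega$ metrics $g_\pm$ of different volumes with
$$
\Lambda_{g_+,\partial M}(\lambda)=\Lambda_{g_-,\partial M}(\lambda).
$$
They can be chosen smooth and equal near $\partial M$. If $M=[0,1]\times T^{n-1}$, they can instead be chosen smooth in the interior.
\end{enumerate}
\end{thm}

\begin{rem}
The pairs $(\Gamma,\lambda)$ left out by these theorems are those for which $\Gamma$ is dense and $\lambda\geq0$. For these pairs \eqref{eqw} has only the trivial solution. Indeed, testing it against $w-1\in H^1_0(M)$ gives
$$
\int_M|dw|_g^2\,dVol_g=-\lambda\int_M(w^p-w)(w-1)\,dVol_g\leq0 .
$$
We have therefore determined exactly the pairs $(\Gamma,\lambda)$ for which the gauge \eqref{eqw} can produce counterexamples.
\end{rem}

\begin{rem}
Let $\lambda=0$ and suppose that $g$ has modulus $s\log(1/s)$. Extend $g$ across a piece of $\Gamma$ with the same modulus. If $w$ satisfies \eqref{eqw}, the extension of $w-1$ by zero is harmonic. Symmetric divergence form elliptic equations with this modulus have the unique continuation property \cite[Theorem 1.1]{Jez}, so $w=1$. On the scale $s\log^a(1/s)$, the gauge thus produces counterexamples at zero frequency if and only if $a>1$.
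\end{rem}

\begin{rem}
The two preceding remarks concern the gauge \eqref{eqw} only. We do not prove uniqueness in the Calder\'on problem for Osgood or Lipschitz metrics. Nor do we decide whether H\"older metrics are determined by global data at zero frequency.
\end{rem}

Let us outline the proof. We need a harmonic function which vanishes to infinite order on $\Gamma$. We add to $g_0$ a small anisotropy which oscillates faster and faster near $\Gamma$. At every point, it creates approximate solutions which are localized relative to a weight that is flat on $\Gamma$. Condition \eqref{osgood} allows their frequency to become infinite within a finite distance. A random sum of these wave packets has quantitatively non-degenerate critical points, and a very small change of the metric then turns it into an exact solution.

\subsection{Earlier work}

Uniqueness for smooth metrics from one boundary patch was proved in \cite{OA1}. It was extended in \cite{CFKU} to magnetic Schr\"odinger operators, and in particular to every fixed frequency. Some roughness is therefore necessary in both of our theorems. The much more regular counterexamples of \cite{DHKN,DEHKN} concern different equations, in which the zero order term restricts the invariance under diffeomorphisms. For scalar conductivities and global data, non-uniqueness has been obtained in $L^\infty$ \cite{OA2} and in Sobolev classes below $W^{1,2}$ \cite{Sob}, whereas uniqueness holds in dimension three for H\"older exponents close enough to $1$ \cite{Liu}.

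The first counterexample to unique continuation with H\"older coefficients is due to Pli\'s \cite{Pli}. Miller \cite{Mil} gave one in divergence form, and this is the input of \cite{DKN}. Mandache \cite{Man} reached every non-Osgood modulus. Inserting his example in the argument of \cite{DKN} already gives $C^\omega$ counterexamples on the toroidal ring, apart from the question of interior smoothness mentioned in \cite{DKN}. Filonov \cite{Fil} constructed a compactly supported eigenfunction of a divergence form operator; see also \cite{KLP}. Proposition \ref{eigen} below is an analogue for the Laplace--Beltrami operator.

These constructions pass from one explicit mode to the next in a separable geometry. What is new here is a construction for an arbitrary background metric and for level hypersurfaces of arbitrary topology. We keep from the earlier examples the idea of raising the frequency by means of an oscillating anisotropy. Our wave packets are H\"ormander's approximate solutions at points where the bracket condition for Carleman estimates fails \cite{Hor}. Obtaining quantitative transversality from a sum of localized functions is in the spirit of Donaldson \cite{Don}, although a first moment argument is enough for us.

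\section{Counterexamples to unique continuation}\label{UC}

The aim of this section is the following result.

\begin{prop}\label{UCP}
Let $(X,g_0)$ be a smooth closed manifold of dimension $n\geq3$ and let $\rho\in C^\infty(X)$. Let $K\subset X$ be a compact set on which $d\rho\neq0$ and whose interior meets $\{\rho>0\}$. Let $\omega$ be non-Osgood, $\kappa\in\R$ and $\epsilon>0$. On a neighbourhood of $K$ there exist a metric $g$, with conductivity $A$, and a smooth real function $u$ such that:
\begin{enumerate}
\item $\|g-g_0\|_{C^\omega}<\epsilon$, and $g$ is smooth on $\{\rho>0\}$;
\item $g=g_0$ and $u=0$ on $\{\rho\leq0\}$;
\item $A\,du$ is smooth and $\Delta_gu+\kappa u=0$;
\item $\int_Ku\,dVol_g\neq0$.
\end{enumerate}
\end{prop}

Let $A_0$ be the conductivity of $g_0$. Balls and covariant derivatives refer to $g_0$. We denote by $U$ a neighbourhood of $K$ on whose closure $d\rho\neq0$. The construction depends on a small parameter $h>0$. We shall shrink $U$ finitely many times, independently of $h$. Constants are independent of $h$ and of the point considered, and $o(1)$ denotes a quantity which tends to $0$ uniformly as $h\to0$.

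\subsection{An oscillating conductivity}

We start with the profile of the oscillation. The proof uses $n\geq3$.

\begin{lem}\label{profile}
There exist $\gamma_0>0$ and a smooth symmetric contravariant tensor $P(x,\theta)$ on $\overline U$, $2\pi$-periodic in $\theta$, such that $P\,d\rho=0$ and such that for each $(x,\theta)$ some covector $\xi$ satisfies
\begin{equation}\label{negative}
A_0(\xi,\xi)=1,\qquad A_0(\xi,d\rho)=0,\qquad \partial_\theta P(\xi,\xi)\leq-\gamma_0 .
\end{equation}
\end{lem}

\begin{proof}
In this proof, traces, norms and eigenvalues are relative to $A_0$. The bundle $E=\ker d\rho$ has rank at least $2$. Hence there are finitely many trace-free symmetric sections $T_1,T_2,\dots$ of $E\otimes E$ without common zero on $\overline U$. Put
$$
T=\sum_j\cos(j\theta)\,T_j,\qquad e=\frac12\sum_j|T_j|^2>0,\qquad
\Pi=A_0-\frac{A_0d\rho\otimes A_0d\rho}{A_0(d\rho,d\rho)} .
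$$
Choose $\epsilon_0>0$ with $\epsilon_0|T|\leq1/n$. The tensor $T+\epsilon_0(|T|^2-e)\Pi$ has mean zero in $\theta$, so it has a periodic primitive $P$. Since $T$ is trace-free, its least eigenvalue on $E$ is at most $-|T|/n$. The least eigenvalue of $\partial_\theta P$ on $E$ is thus at most $-\epsilon_0e$.
\end{proof}

Only the properties of $P$ stated in the lemma will be used.

Next we regularize $\omega$. The function $m(s)=\min\{\omega(s)/s,\log^2s\}$ is non-increasing on $(0,1/2]$. It satisfies $m(2s)\geq m(s)/4$ for $s\leq1/4$, and $\int_0ds/(sm(s))<\infty$. In particular $m(s)\to\infty$ as $s\to0$. Take $\varphi\in C_0^\infty(1,2)$, non-negative with integral $1$, and set
$$
\mu(s)=\epsilon_1\int m(sr)\varphi(r)\,dr,\qquad 0<s\leq1/4 .
$$
The constant $\epsilon_1\in(0,1]$ is fixed in Lemma \ref{modulus}, before $h$ is chosen. The function $\mu$ is smooth and non-increasing, it tends to $\infty$ at $0$, and
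\begin{equation}\label{mu}
\tfrac14\epsilon_1m\leq\mu\leq\epsilon_1m,\qquad |s^j\mu^{(j)}(s)|\leq C_j\mu(s),
\end{equation}
with $C_j$ independent of $\epsilon_1$.

Put $\gamma_1=\gamma_0/100$ and define $\sigma(\rho)$, for small $\rho>0$, by
$$
\int_0^{\sigma(\rho)}\frac{ds}{s\mu(s)}=\gamma_1\rho .
$$
The integral converges because of \eqref{osgood}. Let $\chi$ be smooth and concave on $[0,\infty)$, with $\chi(s)=s$ near $0$ and $\chi=1$ on $[2,\infty)$. Our local length scale is
$$
\tau(\rho)=h\,\chi(\sigma(\rho)/h),
$$
continued by the constant $h$ for larger $\rho$ and by $0$ for $\rho\leq0$. Thus $\tau\leq h$, with equality for $\rho\geq\rho_h$, where $\rho_h\to0$ as $h\to0$. We regard $\tau$ as a function on $X$, and from now on we write
$$
\mu=\mu(\tau),\qquad \delta=\tau\mu .
$$
On $\{\rho>0\}$ we have $1/\mu=o(1)$ and $\delta\leq\tau\log^2\tau=o(1)$. Since $\tau\leq\sigma\leq2\tau$ wherever $\sigma\leq2h$,
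\begin{equation}\label{tau}
0\leq\tau'\leq2\gamma_1\delta,\qquad|\tau^{(j)}|\leq C_j\tau\mu^j .
\end{equation}
In particular $\tau\leq\rho$ on $\{\rho>0\}$, and $\tau,\mu,\delta$ vary by a factor $1+o(1)$ on a ball $B(x,C\tau(x))$.

Choose $\theta(\rho)$ with $\theta'=1/\tau$, and define on $U$
$$
A_1=A_0+\delta\,P(x,\theta(\rho))\ \text{ for }\rho>0,\qquad A_1=A_0\ \text{ for }\rho\leq0 .
$$
By \eqref{mu} and \eqref{tau},
\begin{equation}\label{A1}
|\nabla^j(A_1-A_0)|\leq C_j\delta\tau^{-j},
\end{equation}
again with $C_j$ independent of $\epsilon_1$. So $A_1$ is uniformly elliptic for small $h$. We shall look for approximate solutions of
$$
L=\dv(A_1d\,\cdot)+\kappa J(A_1)
$$
whose size is given by a positive solution $W(\rho)$ of
$$
W'=\tau^{-4}W,\qquad\rho>0 .
$$
Fix $h$ and $N$. Near $\rho=0$ we have $(\log(\tau^{-N}W))'\geq\frac12\tau^{-4}\geq\frac12\rho^{-4}$. Hence
\begin{equation}\label{flat}
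\tau^{-N}W\to0\quad\text{as }\rho\to0 .
\end{equation}

Consider smooth functions or tensors $f$, defined where $\rho>0$ and depending on $h$. We call $f$ \emph{moderate}, and write $f\in\cM$, if for every $j$ there are $C,N$ with $|\nabla^jf|\leq C\tau^{-N}$. We call $f$ \emph{negligible}, and write $f\in\cN$, if for every $j$ and $N$ there is $C$ with $|\nabla^jf|\leq C\tau^N$. As $d\log W$ is moderate, the classes $W\cM$ and $W\cN$ are characterized by the same bounds multiplied by $W$. They are stable under differentiation and under multiplication by moderate tensors. By \eqref{flat}, their elements extend smoothly by zero to $\{\rho\leq0\}$.

\begin{lem}\label{modulus}
One can fix $\epsilon_1$ so that the following holds. If $A-A_1\in\cN$ and $A=A_0$ on $\{\rho\leq0\}$, then, after shrinking $U$, the metric $g$ with conductivity $A$ satisfies $\|g-g_0\|_{C^\omega}<\epsilon$ for small $h$.
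\end{lem}

\begin{proof}
Let $D=A-A_0$. For small $h$, \eqref{mu} and \eqref{A1} give
$$
|D|\leq C\epsilon_1\omega(\tau),\qquad |\nabla D|\leq C\epsilon_1\omega(\tau)/\tau ,
$$
with $C$ independent of $\epsilon_1$. Let $x,y$ be at distance $d>0$, with $\tau(x)\geq\tau(y)$. If $d\geq\tau(x)$, the first bound gives $|D(x)-D(y)|\leq C\epsilon_1\omega(d)$. If $d<\tau(x)$, then $\tau$ is comparable to $\tau(x)$ between $x$ and $y$. The second bound then gives the same estimate, because $\omega(s)/s$ is non-increasing. Finally, $g$ is a smooth function of $A$.
\end{proof}

\subsection{Wave packets}

\begin{lem}\label{packets}
Let $U''\Subset U$. For each $z\in U''$ with $\rho(z)>0$ there are real functions $v_{z,1},\dots,v_{z,n}\in C_0^\infty(B(z,\tau(z)))$ such that
$$
v_{z,j}\in W\cM,\qquad Lv_{z,j}\in W\cN,
$$
uniformly in $z$, and such that the covectors $dv_{z,j}(z)/W(z)$ form an orthonormal basis.
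\end{lem}

\begin{proof}
Write $\tau_z,\delta_z$ for the values at $z$. All bounds below are uniform in $z$ and $h$.

\emph{Step 1: rescaling.} Use a finite atlas in which $x_1=\rho$ and $dm=dx$. Let $\xi$ be given by \eqref{negative} at $(z,\theta(\rho(z)))$. Since $P\,d\rho=0$, the covectors $\xi$ and $d\rho$ are also orthogonal for $A_1(z)$. Choose a matrix $S$, bounded together with its inverse, such that $SA_1(z)S^T=I$ and such that its first two rows are positive multiples of $d\rho$ and $\xi$. Put $y=S(x-z)/\tau_z$. Then $\rho=\rho(z)+\ell\tau_zy_1$, where $\ell$ is bounded above and below by positive constants. On a fixed small ball about $y=0$,
$$
\tau_z^2L=\partial_i(a^{ij}\partial_j)+q,\qquad a=I+\delta_zb(y),\qquad b(0)=0 .
$$
By \eqref{A1}, $b$ and $q$ are bounded in $C^\infty$. The contribution of $A_0$ to $\nabla b$ is $O(1/\mu)$. The contributions of the variation of $\delta$ and of the $x$-dependence of $P$ are $O(\delta_z)$. Therefore
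\begin{equation}\label{db}
\partial_1b(0)=\ell\,S(\partial_\theta P)S^T+o(1),\qquad \partial_jb(0)=o(1)\quad(j\geq2).
\end{equation}
With $\nu=\ell\tau_z^{-3}$, the weight takes the form
$$
W=W(z)\exp\big(\nu(y_1+\delta_z\psi(y_1))\big),\qquad\psi(0)=\psi'(0)=0 .
$$
Here $1+\delta_z\psi'=(\tau_z/\tau)^4$, so \eqref{tau} gives $|\psi''|\leq10\gamma_1\ell=\ell\gamma_0/10$.

\emph{Step 2: the phase.} Let $\zeta=e_1+ie_2$. We look for $\Phi=\zeta\cdot y+\delta_z\Psi(y)$, with $\Psi=\frac12Hy\cdot y+O(|y|^3)$, such that
\begin{equation}\label{eik}
\delta_z^{-1}a(d\Phi,d\Phi)=2\zeta\cdot\nabla\Psi+\delta_z\nabla\Psi\cdot\nabla\Psi+b(d\Phi,d\Phi)
\end{equation}
vanishes to infinite order at $0$. The linear terms vanish when
$$
H\zeta=f,\qquad f=-\tfrac12\nabla\big(b(\zeta,\zeta)\big)(0).
$$
Put $\gamma=-\frac12(\re f_1+\im f_2)$. By \eqref{db}, \eqref{negative} and $P\,d\rho=0$,
$$
\gamma=-\tfrac14\ell\,\partial_\theta P(\xi,\xi)+o(1)\geq\ell\gamma_0/5 .
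$$
The vector $f'=f+\gamma\zeta$ satisfies $\im f'_2=-\re f'_1$. So there is a bounded real symmetric matrix $H'$ with $H'e_1=\im f'$ and $H'e_2=-\re f'$. Then $H=-\gamma I+iH'$ solves $H\zeta=f$.

For $j\geq2$, the terms of degree $j$ in \eqref{eik} prescribe $\zeta\cdot\nabla\Psi_{j+1}$ in terms of the lower homogeneous parts $\Psi_2,\dots,\Psi_j$. The operator $\zeta\cdot\nabla$ maps the homogeneous polynomials of degree $j+1$ onto those of degree $j$. Using fixed right inverses, we get a formal solution each of whose coefficients is uniformly bounded. Borel's lemma, with cut-offs depending only on these bounds, gives a function $\Psi$ which is bounded in $C^\infty$. Now
$$
\re\Psi-\psi\leq\Big(-\frac{\ell\gamma_0}{10}+\frac{\ell\gamma_0}{20}+C|y|\Big)|y|^2,
$$
and $\nu\delta_z\geq\ell\tau_z^{-2}$. On a fixed smaller ball we obtain, for some $\gamma_2>0$,
\begin{equation}\label{gauss}
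W(z)\,|e^{\nu\Phi}|\leq W\exp\big(-\gamma_2|y|^2/\tau_z^2\big).
\end{equation}

\emph{Step 3: the amplitude.} We have
\begin{equation}\label{wkb}
e^{-\nu\Phi}\tau_z^2L(e^{\nu\Phi}\alpha)=\nu^2a(d\Phi,d\Phi)\alpha+\nu\,\mathcal T\alpha+\tau_z^2L\alpha,
\end{equation}
where $\mathcal T=2a(d\Phi,d\,\cdot)+\partial_i(a^{ij}\partial_j\Phi)$. On formal power series, $\mathcal T$ is $2\zeta\cdot\nabla$ plus terms which do not lower the degree. We can therefore solve, degree by degree,
$$
\mathcal T\alpha_0=0,\qquad\mathcal T\alpha_l=-\tau_z^2L\alpha_{l-1},\quad\alpha_l(0)=0\quad(l\geq1).
$$
We do so once with $\alpha_0=1+O(|y|)$, and once with $\alpha_0=y_j+O(|y|^2)$ for each $j\geq3$. Apply Borel's lemma, uniformly as before, to $\sum_l\nu^{-l}\alpha_l$, viewed as a series in $(y,\nu^{-1})$. The resulting $\alpha$ is bounded in $C^\infty$. The right-hand side of \eqref{wkb} and each of its $y$-derivatives are $O(\nu^2(|y|+\nu^{-1})^N)$ for every $N$.

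Multiply $W(z)e^{\nu\Phi}\alpha$ by a fixed cut-off in $y$ which has small support and equals $1$ near $0$. By \eqref{gauss}, the product $v$ satisfies $v\in W\cM$ and $Lv\in W\cN$. The $y$-gradient of $v/W(z)$ at $0$ is $\nu\zeta+O(1)$ for the first choice of $\alpha_0$, and $e_j+O(\nu^{-1})$ for the others. Take the real and imaginary parts of the first function, divided by $\nu$, and the real parts of the others. Their $y$-gradients at $0$ are $W(z)(e_j+o(1))$, $1\leq j\leq n$. Suitable linear combinations with coefficients $O(\tau_z)$ are the required $v_{z,j}$.
\end{proof}

\subsection{A random superposition}

Let $u\in W\cM$ be real and put $G=du/W\in\cM$. We call $u$ \emph{non-degenerate} on a set if there is $N$, independent of $h$, such that at each point of this set where $\rho>0$,
\begin{equation}\label{nondeg}
|G|\geq\tau^{2N}\qquad\text{or}\qquad\min_{|e|=1}|\nabla_eG|\geq\tau^N .
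\end{equation}

\begin{lem}\label{random}
Let $U'\Subset U''\Subset U$ be open, and let $u_0\in W\cM$ be real. There is a real $v\in W\cM$, supported within distance $h$ of $U''$, such that $Lv\in W\cN$, $|dv|\leq W$, and $u_0+v$ is non-degenerate on $U'$.
\end{lem}

\begin{proof}
For each dyadic number $\vartheta<2h$, choose a maximal $\vartheta^{N_0}$-separated subset of $U''\cap\{\vartheta/2<\tau\leq\vartheta\}$. Let $Z$ be the union of these sets. The packets are uniformly in $W\cM$. So if $N_0$ is large, then for every $x\in U''\cap\{\rho>0\}$ there is $z\in Z$ with
\begin{equation}\label{span}
|dv_{z,1}(x)\wedge\dots\wedge dv_{z,n}(x)|\geq\tfrac12W(x)^n .
\end{equation}
A point $x$ lies in at most $C\tau(x)^{-nN_0}$ of the balls $B(z,\tau(z))$, $z\in Z$. Put
$$
v=\sum_{z\in Z}\tau(z)^{N_1}\sum_{j=1}^nt_{z,j}\,v_{z,j},\qquad t_{z,j}\in[-1,1].
$$
The sum is locally finite in $\{\rho>0\}$. Uniformly in the coefficients, $v\in W\cM$ and $Lv\in W\cN$. If $N_1$ is large, then also $|dv|\leq W$. Let $G=d(u_0+v)/W$, and choose $N_2\geq1$, independent of the coefficients, with $|G|+|\nabla G|+|\nabla^2G|\leq\tau^{-N_2}$.

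Now let the $t_{z,j}$ be independent and uniformly distributed. Fix $x\in U''\cap\{\rho>0\}$ and condition on all coefficients except the $n$ attached to the point $z$ in \eqref{span}. Then $G(x)$ is uniformly distributed on a parallelepiped of volume at least $C^{-1}\tau(x)^{nN_1}$. Hence
\begin{equation}\label{prob}
\mathbb P\big(|G(x)|\leq r\big)\leq Cr^n\tau(x)^{-nN_1}\qquad(r>0).
\end{equation}

Let $N=n(N_1+N_2)+2$. Suppose that \eqref{nondeg} fails at a point $x\in U'$ with $\vartheta/2<\tau(x)\leq\vartheta$. Then $|G(x)|\leq\vartheta^{2N}$, and $|\nabla_eG(x)|\leq\vartheta^N$ for some unit vector $e$. In normal coordinates at $x$, consider the cylinder centred at $x$ with axis $e$, length $\vartheta^N$ and radius $\vartheta^{2N}$. By Taylor's formula, it is contained in
$$
E_\vartheta=\{x'\in U'':\ \vartheta/4\leq\tau(x')\leq2\vartheta,\ |G(x')|\leq C_1\vartheta^{2N-N_2}\}
$$
for a fixed $C_1$. So $E_\vartheta$ has volume at least $C^{-1}\vartheta^{(2n-1)N}$. By \eqref{prob} and Fubini's theorem, the expected volume of $E_\vartheta$ is at most $C\vartheta^{n(2N-N_1-N_2)}$. Markov's inequality bounds the probability of such a failure by
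$$
C\vartheta^{N-n(N_1+N_2)}=C\vartheta^2 .
$$
The sum over dyadic $\vartheta<2h$ is less than $1$ for small $h$. Some choice of the coefficients therefore has the required property.
\end{proof}

\subsection{Removal of the error}

We first write the error as a divergence. The resulting flux is carried out of $K$ in the direction of increasing $\rho$.

\begin{lem}\label{flux}
Let $F\in W\cN$ on $U$. After shrinking $U$, we have $F=\dv V$ for a vector field $V\in W\cN$.
\end{lem}

\begin{proof}
Take $\phi\in C_0^\infty(U)$ equal to $1$ near $K$, and a vector field $Y$ on $X$ with $Y\rho=1$ on $U$. Choose $s_0>0$ so that the trajectories of $Y$ issued from the support of $\phi$ stay in $U$ during the time $s_0$. For $f\in W\cN$ and $0\leq s\leq s_0$, let $f_s\,dm$ be the push-forward of $\phi f\,dm$ by the flow at time $s$. Then $\partial_sf_s+\dv(f_sY)=0$, so
\begin{equation}\label{sweep}
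\dv\Big(Y\int_0^{s_0}f_s\,ds\Big)=\phi f-f_{s_0}.
\end{equation}
The flow increases $\rho$ by $s$ along these trajectories, and $\tau^NW$ is non-decreasing in $\rho$ for $N\geq0$. Hence $f_s\in W\cN$, uniformly in $s$.

Put $F^0=F$ and $F^{j+1}=(F^j)_{s_0}$. The function $F^j$ is supported in $\{\rho\geq js_0\}$, so it vanishes once $js_0>\max\rho$. Summing \eqref{sweep} over $f=F^j$ gives the result on the set where $\phi=1$.
\end{proof}

Away from the critical points of $u$, such a flux can be absorbed into the conductivity. The function $\eta$ in the next lemma will be needed only in Section \ref{global}.

\begin{lem}\label{exact}
Let $u\in W\cM$ be non-degenerate on $U$, with $Lu\in W\cN$. After shrinking $U$, the following holds for some $N',N''$ and all small $h$. Put $r_z=\tau(z)^{N'}$, where $z$ runs over the critical points of $u$ in $\{\rho>0\}$.
\begin{enumerate}
\item[(a)] The balls $B(z,3r_z)$ are disjoint. One can add to $u$ an element of $W\cN$ supported in these balls so that
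\begin{equation}\label{prepared}
Lu=0\ \text{ on each }B(z,r_z),\qquad|du|\geq\tau^{N''}W\ \text{ off }\bigcup_zB(z,r_z/2).
\end{equation}
\item[(b)] Suppose that \eqref{prepared} holds and that $Lu=\dv V+\kappa\eta u$, where $V\in W\cN$, $\eta\in\cN$, and $\eta=0$ on the balls $B(z,r_z)$. Then there is a conductivity $A$ with
$$
A-A_1\in\cN,\qquad J(A)=J(A_1)-\eta,\qquad\dv(A\,du)+\kappa J(A)u=0 .
$$
It equals $A_1$ outside the union of these balls and of the supports of $V$ and $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $N$ be as in \eqref{nondeg}, and let $\tau^{-N_2}$ bound $G$ and its first two derivatives. At a critical point $z$, Taylor's formula gives
$$
|G(x)|\geq\tfrac12\tau(z)^N\dist(x,z)\qquad\text{for }\dist(x,z)\leq\tau(z)^{N+N_2+1}.
$$
The balls are thus disjoint if $N'=N+N_2+2$. Suppose that $|G(x)|\leq\tau(x)^{N+N'+1}$. Then the second alternative of \eqref{nondeg} holds at $x$. Since $N+N'+1>2N+N_2$, Newton's method gives a zero $z$ of $G$ with
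$$
\dist(x,z)\leq2\tau(x)^{N'+1}<r_z/2 .
$$
Hence $|G|\geq\tau^{N+N'+1}$ off the balls $B(z,r_z/2)$.

Solve $Lf_z=-Lu$ in $B(z,3r_z)$ with zero boundary values. After dilation to the unit ball, the operator is uniformly elliptic, its coefficients are bounded in $C^\infty$, and its potential is $O(r_z^2)$. We may assume $N\geq4$, so $W$ is comparable to $W(z)$ on the ball. Schauder estimates give $f_z\in W\cN$, uniformly in $z$. Add $\sum_z\chi_zf_z$ to $u$, where the moderate cut-off $\chi_z$ equals $1$ on $B(z,r_z)$ and is supported in $B(z,2r_z)$. This changes $G$ by a negligible term, so \eqref{prepared} holds with $N''=N+N'+2$.

(b) On $B(z,r_z)$ we have $\dv V=0$. The Poincar\'e lemma gives $\iota_Vdm=d\Omega_z$ there, with $\Omega_z\in W\cN$ uniformly in $z$. Subtract $d(\chi'_z\Omega_z)$ from $\iota_Vdm$, where $\chi'_z\in C_0^\infty(B(z,r_z))$ is moderate and equals $1$ on $B(z,2r_z/3)$. This does not change $\dv V$. We may thus assume that $V=0$ on every $B(z,2r_z/3)$.

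Put $Y=V/W\in\cN$, $G=du/W$ and $G^\sharp=A_1G$, and define
$$
A_2=A_1-\frac{Y\otimes G^\sharp+G^\sharp\otimes Y}{G(G^\sharp)}+\frac{G(Y)\,G^\sharp\otimes G^\sharp}{G(G^\sharp)^2},
$$
with $A_2=A_1$ on the balls $B(z,2r_z/3)$. By \eqref{prepared}, $A_2-A_1$ is smooth and negligible. Moreover $A_2\,du=A_1\,du-V$.

It remains to adjust the determinant. For a function $s$, set
$$
A=A_2+s\Big(A_2-\frac{A_2G\otimes A_2G}{A_2(G,G)}\Big).
$$
Then $A\,du=A_2\,du$ and $\det A=(1+s)^{n-1}\det A_2$. The equation $J(A)=J(A_1)-\eta$ has a negligible solution $s$, which vanishes on the balls $B(z,2r_z/3)$. So $A-A_1\in\cN$, and $A$ is positive for small $h$. Finally,
$$
\dv(A\,du)+\kappa J(A)u=Lu-\dv V-\kappa\eta u=0 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{UCP}]
Apply Lemma \ref{random} with $u_0=0$ and $K\subset U'$, and then Lemma \ref{exact}(a). We obtain $u\in W\cM$ with $Lu\in W\cN$ which satisfies \eqref{prepared}.

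If $\int_KuJ(A_1)\,dm=0$, we make one more change. The set $K$ contains a fixed ball on which $\tau=h$ for small $h$. Within it, and outside the disjoint balls $B(z,r_z)$, place a standard non-negative bump function of radius $h^{N'+1}$. Add to $u$ its product with $e^{-1/h}W$. This term is in $W\cN$. So \eqref{prepared} persists, with $N''$ increased by $1$, and the integral is now non-zero.

Write $Lu=\dv V$ by Lemma \ref{flux}, and apply Lemma \ref{exact}(b) with $\eta=0$. Extend $A$ by $A_0$ and $u$ by $0$ to $\{\rho\leq0\}$, and fix $h$ small. The first two properties follow from the construction and Lemma \ref{modulus}. Both $u$ and $A\,du$ belong to $W\cM$. They are therefore smooth across $\{\rho=0\}$, and the equation holds there as well. The last property holds because $J(A)=J(A_1)$.
\end{proof}

\section{Counterexamples to uniqueness}

\subsection{Partial data at zero frequency}

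The hypothesis $\overline\Gamma\neq\partial M$ lets us push the critical points of a defining function out of $M$.

\begin{lem}\label{rho}
Let $X$ be the double of $M$, and assume that $\overline\Gamma\neq\partial M$. There is $\rho\in C^\infty(X)$ which vanishes on $\Gamma$, is positive in the interior $M^\circ$, and has no critical point on $M$.
\end{lem}

\begin{proof}
Choose $\rho_0\in C^\infty(X)$ which is positive on $M^\circ$, vanishes on $\partial M$ with non-zero differential, and has finitely many critical points in $M$. Let $\Xi$ be a diffeomorphism of $X$ which fixes $\Gamma$ pointwise and pushes $M$ inwards near a point of $\partial M\setminus\overline\Gamma$. Then $\Xi(M)\subset M$, and $M^\circ\setminus\Xi(M)$ is open and non-empty. As $M^\circ$ is connected, a diffeomorphism with compact support in $M^\circ$ moves all these critical points into that open set. We may thus assume that they lie there, and we take $\rho=\rho_0\circ\Xi$.
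\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Extend $g_0$ smoothly to the double $X$. Apply Proposition \ref{UCP} with $K=M$, $\kappa=0$ and the function $\rho$ of Lemma \ref{rho}. The metric $g$ is smooth in $M^\circ$, and both $u$ and $A\,du$ vanish on $\Gamma$. For small $|s|$, the function $w=1+su$ satisfies \eqref{eqw} with $\lambda=0$, and $w^\beta=c_s^4$. Proposition \ref{gauge} gives the equality of the DN maps. Moreover
$$
\frac d{ds}\Big|_{s=0}Vol_{c_s^4g}(M)=\frac{2n}{n-2}\int_Mu\,dVol_g\neq0,
$$
so the volume is strictly monotone in $s$ near $0$.

For the last assertion, take coordinates $(x',x_n)$ centred at the given point, in which $M=\{x_n\geq0\}$. Let $\rho=r^2-|x'|^2-x_n$ in this chart, with $r$ small, and let $K=\{0\leq x_n\leq r^2-|x'|^2\}$. Apply Proposition \ref{UCP}, with a smaller $\epsilon$ if necessary, and extend $g$ by $g_0$ and $u$ by $0$ to $M\setminus K$. The rest of the argument is unchanged.
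\end{proof}

On the toroidal ring with $\Gamma=\{1\}\times T^{n-1}$, one can simply take $\rho=1-t$. The metric is then smooth up to the other end, as it is in \cite{DKN}.

\subsection{Partial data at non-zero frequency}

For $\lambda\neq0$, equation \eqref{eqw} is non-linear. We reduce it to a linear one by taking both metrics conformal to a third.

\begin{lem}\label{linear}
Let $g$ be a continuous metric with conductivity $A$, for which $\lambda$ is not a Dirichlet eigenvalue. Let $u$ and $A\,du$ be smooth on $M$ and vanish on $\Gamma$. Assume that
$$
\Delta_gu=\beta\lambda u,
$$
and that $\int_Mu\,dVol_g$ and $\int_Mu^3\,dVol_g$ are not both zero. Then there are metrics $g_\pm=\psi_\pm^\beta g$ of different volumes with $\Lambda_{g_+,\Gamma}(\lambda)=\Lambda_{g_-,\Gamma}(\lambda)$. The functions $\psi_\pm$ are as close to $1$ in $C^\infty(M)$ as we wish, and they equal $1$ where $u=0$.
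\end{lem}

\begin{proof}
The function
$$
R(s)=s\left(\frac2n\int_0^1r^{\frac2n-1}\Big(\frac{\beta sr}{\sinh\beta sr}\Big)^{1-\frac2n}dr\right)^{n/2}
$$
is smooth and odd, with $R'(0)=1$. For $s>0$ we have $R^{2/n}=\frac2n\int_0^s(\beta/\sinh\beta r)^{1-2/n}dr$. Differentiating and using parity, we get for all $s$
\begin{equation}\label{ode}
R'(s)^{\frac n{n-2}}\sinh\beta s=\beta R(s).
\end{equation}
For small $\varepsilon>0$, define functions on $M$ by
$$
s=R^{-1}(\varepsilon u),\qquad\psi_\pm=R'(s)^{1/2}e^{\pm s},\qquad w=e^{2s}.
$$
Then $g_+=w^\beta g_-$. The conductivity $A_-=\psi_-^2A$ of $g_-$ satisfies $A_-dw=2\varepsilon A\,du$. By \eqref{ode},
$$
J(A_-)(w^p-w)=2J(A)R'(s)^{\frac n{n-2}}\sinh\beta s=2\beta\varepsilon J(A)u .
$$
Thus $w$ satisfies \eqref{eqw} for the metric $g_-$. For small $\varepsilon$, the min-max principle shows that $\lambda$ is not a Dirichlet eigenvalue for $g_-$. Proposition \ref{gauge} gives the equality of the DN maps.

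Using \eqref{ode} once more, together with $s=\varepsilon u+O(\varepsilon^3)$, we find
\begin{align*}
Vol_{g_+}(M)-Vol_{g_-}(M)&=2\beta\varepsilon\int_Mu\,\frac{\sinh(n\beta s/2)}{\sinh\beta s}\,dVol_g\\
&=n\beta\varepsilon\int_Mu\,dVol_g+\frac{n(n^2-4)\beta^3}{24}\,\varepsilon^3\int_Mu^3\,dVol_g+O(\varepsilon^5).
\end{align*}
This is non-zero for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Freq}(i)]
Apply Proposition \ref{UCP} with $K=M$, $\kappa=-\beta\lambda$ and the function $\rho$ of Lemma \ref{rho}. If $g$ is close enough to $g_0$, then $\lambda$ is not a Dirichlet eigenvalue for $g$. We conclude by Lemma \ref{linear}.
\end{proof}

\subsection{Global data at negative frequency}\label{global}

For global data we need a solution which vanishes to infinite order on the whole boundary. We write $T^{n-1}=(\R/2\pi\mathbb Z)^{n-1}$.

\begin{prop}\label{eigen}
Let $\kappa>0$ and let $\omega$ be non-Osgood. There exist $t_*>0$, a $C^\omega$ metric $g$ on $\R\times T^{n-1}$ with conductivity $A$, and a smooth real function $u$, such that:
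\begin{enumerate}
\item $g$ is smooth for $0<t<2t_*$, while outside this region $g$ has constant coefficients and $u=0$;
\item $A\,du$ is smooth, $\Delta_gu+\kappa u=0$, and $\int u^3\,dVol_g\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the construction of Section \ref{UC} near $t=0$, join it to a single Fourier mode, and reflect.

\emph{Step 1: the background.} Take $U=(-1,5)\times T^{n-1}$, viewed inside a closed manifold, and $K=[0,4]\times T^{n-1}$. Let $\rho=t$ and $dm=dt\,dx$. Let $b(t)$ be smooth, with $1\leq b\leq2$, $b=2$ for $t\leq1$ and $b=1$ for $t\geq2$. In the coordinates $(t,x_1,\dots,x_{n-1})$, put
$$
A_0=\mathrm{diag}(1,b^2,1,\dots,1),\qquad
P=\sin\theta\,(\partial_1\otimes\partial_2+\partial_2\otimes\partial_1)+\tfrac12\sin2\theta\;\partial_2\otimes\partial_2 .
$$
The $(x_1,x_2)$ block of $\partial_\theta P$ has determinant $-\cos^2\theta$, and it equals $\mathrm{diag}(0,-1)$ when $\cos\theta=0$. So it always has a negative eigenvalue. By compactness, $P$ has the properties listed in Lemma \ref{profile}. We let $h\to0$ through values for which $k=h^{-4}$ is an integer. For small $h$ we have $\tau=h$ on $\{t\geq1/4\}$, and we normalize $W$ by $W=e^{k(t-4)}$ there.

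\emph{Step 2: a Fourier mode.} The tensor $A_1$ depends only on $t$, and $A_1^{11}=b^2$. Hence $L(a(t)\cos kx_1)=0$ if
\begin{equation}\label{mode}
a''=\big(k^2b^2-\kappa J(A_1)\big)a .
\end{equation}
Take a solution with $a>0$ and $a'=kba$ at $t=1/4$. The function $D=a'/a-kb$ vanishes at $t=1/4$ and satisfies $D'=-(2kb+D)D+O(k)$. For a large constant $C$ and all large $k$, it cannot leave $[-C,C]$ on $[1/4,5)$. Normalize $a(4)=1$. Then $a$ is comparable to $\exp(-k\int_t^4b)$. Thus $a\leq CW$ on $[1/4,5)$, $a\geq W/C$ on $[2,5)$, and $a\leq Ce^{-k/2}W$ on $[1/4,1/2]$.

Let $u_0$ be $a(t)\cos kx_1$ times a fixed cut-off in $t$, equal to $0$ for $t\leq1/3$ and to $1$ for $t\geq1/2$. The preceding bounds and \eqref{mode} give
$$
u_0\in W\cM,\qquad Lu_0\in W\cN,\qquad|du_0|\geq kW/C\ \text{ for }t\geq2 .
$$
Apply Lemma \ref{random} with $U'=\{-1/4<t<2\}$ and $U''=\{-1/2<t<5/2\}$. Since $|dv|\leq W$, the function $u=u_0+v$ satisfies $|du|\geq W$ for $t\geq2$. It is therefore non-degenerate on all of $U$, and its critical points lie in $\{t<2\}$. Modify it as in Lemma \ref{exact}(a). For $t\geq3$ we still have $u=a\cos kx_1$ and $Lu=0$.

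\emph{Step 3: closing the flux.} Put $I(t,x)=\int_0^tLu(t',x)\,dt'$. It belongs to $W\cN$, because $\tau^NW$ is non-decreasing. For $t\geq3$ it equals a function $I_0(x)$, all of whose derivatives are $O(h^NW(3))$ for every $N$. Let $m_0$ be twice the mean of $I_0$. Inverting the flat Laplacian on $T^{n-1}$, we write
$$
I_0=m_0\cos^2kx_1+\dv_xY_0 ,
$$
where $m_0$ and $Y_0$ obey the same bounds. Let $\phi(t)$ be smooth, equal to $1$ for $t\leq3$ and to $0$ for $t\geq7/2$. Then
$$
Lu=\partial_t(\phi I)-\phi'I_0=\dv V+\kappa\eta u,
$$
where
$$
V=\phi I\,\partial_t-\phi'Y_0\in W\cN,\qquad\eta=-\frac{m_0\,\phi'\cos kx_1}{\kappa a}\in\cN .
$$
Apply Lemmas \ref{exact}(b) and \ref{modulus}, and fix $h$ small. We obtain on $\{t\leq4\}$ a $C^\omega$ conductivity $A$, smooth for $t>0$, with $\dv(A\,du)+\kappa J(A)u=0$. For $t\leq0$ we have $A=A_0$ and $u=0$. For $7/2<t\leq4$ we have $A=A_1$ and $u=a\cos kx_1$.

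\emph{Step 4: reflection.} Continue $A$ to $t\geq4$ as a smooth positive matrix depending only on $t$, with $A^{tt}=A^{11}=1$ and $A^{tj}=0$. By adjusting $A^{22}$, we can arrange that $\kappa J(A)\leq k^2+1$ for $t\geq4$, and that $A$ is constant and diagonal with $\kappa J(A)=k^2+1$ for $t\geq5$. Continue $u=a\cos kx_1$ by solving $a''=(k^2-\kappa J(A))a$.

As long as $a>0$, the derivative of $\arctan(a'/a)$ is at least $-1$. This angle exceeds $1$ at $t=4$ when $k$ is large. Hence $a$ and $a'$ are positive on $[4,5]$. For $t\geq5$ we then have $a(t)=a(t_*)\cos(t-t_*)$, with $5<t_*<5+\pi/2$. Keep $A$ and $u$ on $\{t\leq t_*\}$ and extend them by reflection in $t=t_*$. Both extensions are smooth across $t=t_*$. All the required properties now hold, except perhaps $\int u^3\,dVol_g\neq0$.

\emph{Step 5: the cubic moment.} Suppose that this integral vanishes. Let $H\neq\mathrm{Id}$ be an increasing diffeomorphism of $\R$ with $H(s)\geq s$, equal to the identity outside a compact subset of $(a(5),a(t_*))$. In the slab $5<t<2t_*-5$, replace $u$ by $H(u)$, and divide $A^{tt}$ and $A^{11}$ by $H'(u)$. Then choose $A^{22}$ so that $J(A)$ is multiplied by $u/H(u)$, which is understood to be $1$ where $H(u)=u$. These changes have compact support in the slab. Since $u$ depends only on $t$ and $x_1$ there, they alter neither $A\,du$ nor $J(A)u$, so the equation still holds. The cubic moment increases by the integral over the slab of $u\,(H(u)^2-u^2)\,dVol_g$, which is positive.
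\end{proof}

\begin{proof}[Proof of Theorem \ref{Freq}(ii)]
A negative $\lambda$ is never a Dirichlet eigenvalue. Apply Proposition \ref{eigen} with $\kappa=-\beta\lambda>0$.

If $M$ is the toroidal ring, identify it with $[0,2t_*]\times T^{n-1}$. Lemma \ref{linear}, with $\Gamma=\partial M$, gives metrics $g_\pm$ which are smooth in the interior.

For a general $M$, recall that $T^{n-1}$ embeds in $\R^n$ as a two-sided hypersurface. We can thus embed $[-1,2t_*+1]\times T^{n-1}$ in $M^\circ$. In the two collars where $g$ has constant coefficients, join $g$ to any smooth metric on $M$ by a partition of unity, and extend $u$ by zero. Lemma \ref{linear} applies again with $\Gamma=\partial M$, and the metrics $g_\pm$ are smooth and equal near $\partial M$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CFKU} C.~I. C\^arstea, A. Feizmohammadi, K. Krupchyk, G. Uhlmann, \emph{The anisotropic Calder\'on problem and its linearizations from local boundary measurements}, arXiv:2612.32591.

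\bibitem{DEHKN} T. Daud\'e, A. Enciso, B. Helffer, N. Kamran, F. Nicoleau, \emph{A sharp regularity threshold for uniqueness in Riemannian Calder\'on-type problems}, arXiv:2605.21705.

\bibitem{DHKN} T. Daud\'e, B. Helffer, N. Kamran, F. Nicoleau, \emph{Global counterexamples to uniqueness for a Calder\'on problem with $C^k$ conductivities}, arXiv:2406.14063.

\bibitem{DKN} T. Daud\'e, N. Kamran, F. Nicoleau, \emph{On non-uniqueness for the anisotropic Calder\'on problem with partial data}, arXiv:1901.10467.

\bibitem{Don} S.~K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996), 666--705.

\bibitem{Fil} N. Filonov, \emph{Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci. 106 (2001), 3078--3086.

\bibitem{Hor} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963, Chapters VI and VIII.

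\bibitem{Jez} C. Jeznach, \emph{Elliptic unique continuation below the Lipschitz threshold}, arXiv:2507.23614, revised version.

\bibitem{KLP} S. Krymskii, A. Logunov, F. Pagano, \emph{Eigenfunctions with double exponential rate of localization}, arXiv:2501.15354.

\bibitem{Liu} M. Liu, \emph{Boundary measurements and unique continuation for scalar H\"older conductivities}, arXiv:2612.10207.

\bibitem{Man} N. Mandache, \emph{On a counterexample concerning unique continuation for elliptic equations in divergence form}, Math. Phys. Anal. Geom. 1 (1998), 273--292.

\bibitem{Mil} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974), 105--117.

\bibitem{OA1} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 24 September 2026.

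\bibitem{OA2} OpenAI, \emph{Nonuniqueness for bounded measurable scalar conductivities in three dimensions}, preprint, 23 September 2026.

\bibitem{Pli} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963), 95--100.

\bibitem{Sob} \emph{Sharp nonuniqueness for Calder\'on's problem below $W^{1,2}$}, preprint, arXiv:2612.48640.

\end{thebibliography}

\end{document}
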